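\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\integers}{\mathbb{Z}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mcg}{Mod}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Counting geodesics with an error term]{Geodesics with any number of self-intersections, counted with an error term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count, with a power saving error term, the geodesics of length at most $L$ in the mapping class group orbit of an arbitrary closed curve, or weighted system of curves, on an orientable hyperbolic surface of finite type. The curves need be neither simple nor filling, and the surface need not be closed. This settles a problem posed by A.~Wright.

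We also obtain an asymptotic expansion. For a curve on a surface of genus $g$ with $n$ ends, the count is a finite sum of powers of $L$, up to an error $O(L^{6g-6+2n-\kappa})$ for every $\kappa<1/(3g-2+n)$. The powers are determined by the small eigenvalues of the foliated Laplacian on the moduli space of quadratic differentials. Hyperbolic length can be replaced by the length in any Riemannian metric and, with a smaller exponent, by word length.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{Notation}
Throughout, $S$ is a compact connected orientable surface of genus $g$ with $n\ge 0$ boundary components, and $h=6g-6+2n>0$. We write $\Gamma=\mcg(S)$ for the mapping class group, $\ML$ for the space of measured laminations in the interior of $S$, $m$ for the Thurston measure (normalized by counting integral points), and $i$ for geometric intersection number. A \emph{curve} is a primitive, nontrivial, nonperipheral free homotopy class of unoriented loops. A \emph{multicurve} is a nonempty finite sum $\gamma=\sum a_k\gamma_k$ of distinct curves with real weights $a_k>0$. The curves may cross themselves and each other. Given a notion of length $\ell$, extended linearly to multicurves, we set
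\[
N(L)=\#\{\gamma'\in\Gamma\gamma \mid \ell(\gamma')\le L\}.
\]
Constants implied by $O$, $\ll$ and $\asymp$ may depend on $S$, $\gamma$, $\ell$ and the exponents under discussion.

\medskip

Let $\ell$ be hyperbolic length. M.~Mirzakhani \cite{mir08} proved that $N(L)\sim C_0L^h$ when $\gamma$ is simple, and I.~Rivin \cite{rivin} proved the same when $\gamma$ has one double point. The asymptotic formula is now known for all multicurves, by work of Mirzakhani \cite{mir16} and of V.~Erlandsson and J.~Souto \cite{es16,esbook}, and for many other notions of length \cite{eps,mgt}.

Less is known about the error. On closed surfaces, an error $O(L^{h-\kappa})$ with an unspecified $\kappa>0$ was obtained for \emph{simple} rational multicurves by A.~Eskin, Mirzakhani and A.~Mohammadi \cite{emm}, and for \emph{filling} multicurves by F.~Arana-Herrera \cite{ah}. Both proofs rest on exponential mixing of the Teichm\"uller flow \cite{agy,ar}. The extension to all multicurves is Problem 18.2 in A.~Wright's survey \cite{wright}, and the non-filling case is left open in \cite{ah}. The curves of Rivin's theorem fall in this gap: on a closed surface, a curve with one double point is neither simple nor filling.

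We show (Corollary \ref{powercor}) that there is a $\kappa>0$, depending only on the topology of $S$, such that for \emph{every} multicurve
\[
\boxed{N(L)=C_0L^h+O(L^{h-\kappa}),\qquad C_0>0.}
\]
Here $\ell$ can be the length in a hyperbolic metric (cusps and funnels allowed), the length in any Riemannian metric on $S$, intersection with a filling current on a closed surface, or word length in any finite generating set.

This follows from a more precise statement. Write the distinct eigenvalues below $1/4$ of the foliated Laplacian on the moduli space of quadratic differentials as $s_j(2-s_j)/4$, with $0=s_0<s_1<\dots<1$. By a theorem of A.~Avila and S.~Gou\"ezel \cite{ag}, the $s_j$ can accumulate only at $1$. If $\gamma$ has rational weights and $\ell$ is of one of the first three kinds above, then (Theorem \ref{mainthm})
\[
\boxed{N(L)=\sum_{s_j<\kappa}C_jL^{h-s_j}+O(L^{h-\kappa})\qquad\text{for every } 0<\kappa<\frac{2}{h+2}.}
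\]
For irrational weights, and for word length, we get the same expansion with a smaller explicit range of $\kappa$. For $h>2$ the expansion appears to be new even for simple curves. On the punctured torus, better error terms are known for simple geodesics \cite{mcrivin,risager}, and exact counts for word length are studied in \cite{bfl}. We do not know whether the secondary terms are ever present, and we do not claim that $2/(h+2)$ is optimal.

The proof goes as follows. Modulo the stabilizer of $\gamma$, almost all of $\ML$ is covered by finitely many train track charts on which $i(\gamma,\cdot)$ is linear and positive (Section \ref{tracks}). Each chart singles out one way $\alpha$ of smoothing the crossings of $\gamma$, and $\ell(\phi\gamma)=\ell(\phi\alpha)+O(1)$ whenever $\phi^{-1}$ moves a fixed family of curves into the chart (Section \ref{smoothing}). This lets us approximate the count by a matrix coefficient of $\SL(2,\reals)$ (Sections \ref{spectral} and \ref{counting}).

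Several of the ideas are borrowed. Comparing a curve with simple ones by the trace identity is Rivin's method. Counting by resolving crossings, and the role of $\ML$ modulo the stabilizer, come from \cite{es16,esbook}; see also \cite{lrst}, where that quotient is described by train tracks. The thickening argument is Margulis's, and is used in \cite{emm}. The differential equation for matrix coefficients follows M.~Ratner \cite{ratner}.

\section{Measured laminations and length functions}\label{lengths}

For standard facts on laminations and train tracks see \cite{flp,ph}. Fix a finite filling family $\cB$ of simple curves such that $\lambda\mapsto(i(\lambda,b))_{b\in\cB}$ is injective on $\ML$. This map is piecewise linear. Put
\[
\|\lambda\|=\sum_{b\in\cB}i(\lambda,b),\qquad
|\lambda-\lambda'|=\sum_{b\in\cB}|i(\lambda,b)-i(\lambda',b)|,\qquad
\|\phi\|=\sum_{b\in\cB}\|\phi b\|
\]
for $\lambda,\lambda'\in\ML$ and $\phi\in\Gamma$. The first definition also applies to multicurves. We have $\|\phi\|=\|\phi^{-1}\|$, and only finitely many $\phi$ have norm below a given bound.

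A \emph{chart} is the closed cone $V\subset\ML$ carried by a maximal birecurrent train track, with the linear structure given by the branch weights. On a chart, $|\lambda-\lambda'|$ is comparable to the Euclidean distance. If $h=2$, then $\ML=\reals^2/\pm1$ and $i$ is a multiple of $|\det|$. In this case a chart means the cone spanned by a basis of $\integers^2$ (again the cone of a train track), and the weights are the two coefficients.

We will use the following result of H.~Masur and Y.~Minsky \cite[Lemma 4.5]{mm}.

\begin{lemma}\label{mmlem}
Let $V$ be a chart, and let $\lambda\in V$ have all weights at least $r>0$. Every simple curve $c$ with $i(c,\lambda)<r$ lies in $V$.
\end{lemma}

For $h=2$ this is immediate, since $i(c,xu+yv)=x\,i(c,u)+y\,i(c,v)$ when $c$ is outside the cone spanned by $u$ and $v$.

The functions $i(\mu,\cdot)$, for $\mu$ a lamination or a current, are well known to be convex in every chart, and so is the length in a Riemannian metric. The reason is that the sum of two carried multicurves is obtained from their union by smoothing crossings, and smoothing does not increase length (see \cite{emm,mgt}). Convexity gives the following estimates; compare \cite{luostong}.

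\begin{lemma}\label{liplem}
Let $f$ be homogeneous on $\ML$ and convex in every chart, with $0\le f\le A\|\cdot\|$. Then $f$ is $O(A)$-Lipschitz. In particular,
\begin{equation}\label{lip}
|i(\mu,\lambda)-i(\mu,\lambda')|\ll\|\mu\|\,|\lambda-\lambda'|,\qquad
|\phi\lambda-\phi\lambda'|\ll\|\phi\|\,|\lambda-\lambda'|
\end{equation}
for $\mu,\lambda,\lambda'\in\ML$ and $\phi\in\Gamma$.
\end{lemma}

\begin{proof}
Since $\Gamma$ acts minimally on projective laminations, every nonzero lamination is interior to some chart. A convex function bounded by $O(A)$ on a ball is $O(A)$-Lipschitz on a smaller ball. By compactness and homogeneity, the Lipschitz bound holds when $|\lambda-\lambda'|$ is at most a small constant times $\|\lambda\|$. Otherwise it is trivial. Since $i(\mu,\lambda)\ll\|\mu\|\|\lambda\|$ by compactness, we get the first inequality in \eqref{lip}. Summing it over $\mu\in\phi^{-1}\cB$ gives the second.
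\end{proof}

Now fix a hyperbolic metric with geodesic boundary on $S$. In the proofs, geodesics refer to this metric. Let $d_0$ be the distance in the universal cover $\widetilde S$.

\begin{definition}
A \emph{length function} is the translation length $\ell(c)=\lim_{k\to\infty} d(x,c^kx)/k$ of a $\pi_1(S)$-invariant pseudometric $d$ on $\widetilde S$ such that, for some $C$,
\begin{enumerate}
\item $C^{-1}d_0-C\le d\le Cd_0+C$;
\item $d(x,y)+d(y,z)\le d(x,z)+C$ whenever $y$ lies on the geodesic $[x,z]$.
\end{enumerate}
\end{definition}

By the Morse lemma, Riemannian metrics on $S$ and word metrics on $\pi_1(S)$ give length functions. The word length of a conjugacy class differs from its translation length by $O(1)$, which does not affect our estimates. A filling current on a closed surface gives a length function, with $d(x,y)$ the measure of the geodesics separating $x$ from $y$.

Complete hyperbolic metrics on the interior of $S$ are covered too. Closed geodesics with a bounded number of self-intersections stay in a compact set, so we may cut off the ends without changing the lengths of simple curves or of curves in $\Gamma\gamma$.

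\begin{lemma}\label{crosslem}
Given $k$, there are $R_0,\vartheta>0$ with the following property. If a curve has at most $k$ self-intersections, then every segment of length $R_0$ of its geodesic crosses some $b\in\cB$ at an angle at least $\vartheta$. Hence $\ell\asymp\|\cdot\|$ on such curves, for every length function $\ell$.
\end{lemma}

\begin{proof}
These geodesics stay a definite distance from $\partial S$. If the first claim failed, a limit would be a complete geodesic which stays away from $\partial S$ and crosses no $b$ transversely. This is impossible, as $\cB$ fills. The second claim follows from the first and the collar lemma.
\end{proof}

\begin{theorem}\label{holderthm}
Every length function extends from simple rational multicurves to a homogeneous function $\ell\asymp\|\cdot\|$ on $\ML$, which is $\beta$-H\"older on bounded sets with $\beta=1/3$. For Riemannian metrics and currents we can take $\beta=1$.
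\end{theorem}

\begin{proof}
Work in a chart, with bounded weight vectors $w,w'$. Lifts of train paths are uniform quasigeodesics, so $d$ is additive along them up to $O(1)$ for each cut. For an oriented train path $p$ with $k$ branches, let $d(p)=O(k)$ be the distance between the ends of a lift, and let $w(p)$ be the measure of the leaves following $p$. Cut a periodic train path into blocks of $k$ branches and average over the starting point. For rational $w$ this gives
\[
\ell(w)=\frac1{2k}\sum_p w(p)\,d(p)+O(1/k).
\]
The number $w(p)$ is the length of the intersection of $k$ intervals whose endpoints are linear forms in $w$ with coefficients $O(k)$. So it is $O(k)$-Lipschitz in $w$. For a given $w$, only $O(k)$ paths have $w(p)>0$, because the corresponding bands are separated by leaves which run into a cusp of the track within $k$ steps. Therefore
\[
|\ell(w)-\ell(w')|\ll k^2|w-w'|+1/k.
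\]
Taking $k\asymp|w-w'|^{-1/3}$ gives the H\"older extension. The other claims follow from Lemmas \ref{crosslem} and \ref{liplem}.
\end{proof}

\section{Removing intersections by smoothing}\label{smoothing}

The geodesics of a multicurve $\gamma=\sum a_k\gamma_k$ form a graph $G$; we add a vertex to each component of $G$ which is a circle. Suppose the $a_k$ are integers. Draw $a_k$ parallel copies of $\gamma_k$ close to $G$, with only double points, all near the vertices. Smooth each double point in one of the two possible ways, and discard trivial and peripheral components. We call the result a \emph{resolution} of $\gamma$. Before anything is discarded, the components follow closed edge paths in $G$, which together traverse each edge as often as $\gamma$ does.

Write $\alpha\preceq\gamma$ if $i(\alpha,\cdot)\le i(\gamma,\cdot)$ on $\ML$. The next statement is a form of D.~Thurston's smoothing lemma \cite{dpt}.

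\begin{lemma}\label{maxlem}
For every multicurve $\gamma$ and every $\lambda\in\ML$ there is $\alpha\in\ML$ with $\alpha\preceq\gamma$ and $i(\alpha,\lambda)=i(\gamma,\lambda)$. If $\gamma$ is integral, $\alpha$ can be taken to be a resolution.
\end{lemma}

\begin{proof}
Let $\gamma$ be integral and let $c$ be a simple curve. A curve $c'$ equidistant from the geodesic $c$, and close enough to it, misses the vertices of $G$ and crosses $\gamma$ exactly $i(\gamma,c)$ times. So $i(\alpha,c)\le i(\gamma,c)$ for every resolution $\alpha$.

Now let $Y$ be a complete hyperbolic metric of finite area on the interior of $S$. The identity $\tr A\tr B=\tr AB+\tr AB^{-1}$ shows that the product of the absolute traces of the components of a diagram is at most the sum of the same products for its two smoothings at a double point. Iterating, $\ell_Y(\gamma)\le\max_\alpha\ell_Y(\alpha)+O(1)$, uniformly in $Y$. Pinch $c$, keeping the other Fenchel--Nielsen coordinates fixed, and divide by $2|\log\ell_Y(c)|$. In the limit, $i(\gamma,c)\le\max_\alpha i(\alpha,c)$.

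By density, $i(\gamma,\cdot)=\max_\alpha i(\alpha,\cdot)$ on $\ML$. Rational weights follow by scaling, and real weights by compactness.
\end{proof}

We will twice use the following fact.
\begin{equation}\label{convexfact}
\parbox{0.85\textwidth}{If a convex function on a chart is bounded above by a linear function, and equals it at an interior point, then the two coincide.}
\end{equation}

\begin{theorem}\label{comparethm}
Let $V$ be a chart on which each $i(\gamma_k,\cdot)$ is linear. There is $\alpha\in\ML$ such that $\alpha\preceq\gamma$, $i(\alpha,\cdot)=i(\gamma,\cdot)$ on $V$, and
\[
\ell(\phi\gamma)=\ell(\phi\alpha)+O(1)\qquad\text{for all $\phi\in\Gamma$ with }\phi^{-1}\cB\subset V.
\]
If $\gamma$ is integral, $\alpha$ is a resolution of $\gamma$.
\end{theorem}

\begin{proof}
We prove this for integral $\gamma$, with an error $O(\sum a_k)$ whose constant does not depend on the weights. The general case then follows by scaling, rational approximation, and the continuity of $\ell$ on $\ML$.

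Apply Lemma \ref{maxlem} at an interior point of $V$. By \eqref{convexfact} we get a resolution $\alpha$ with $i(\alpha,\cdot)=i(\gamma,\cdot)$ on $V$. In the same way we get a resolution $\alpha'$ of $\phi\gamma$ with $i(\alpha',\cdot)=i(\phi\gamma,\cdot)$ on $\phi V$. Since $\cB\subset\phi V$,
\[
i(\alpha',b)=i(\phi\gamma,b)=i(\phi\alpha,b)\qquad(b\in\cB).
\]
Thus $\alpha'=\phi\alpha$. Moreover, the closed edge paths defining $\alpha'$ cross each pushed-off curve $b'$ the minimal number of times. So no lift of one of these paths crosses a lift of $b'$ twice.

Let $x_0,x_1,\dots$ be the successive vertices of a lift of one of these paths. We claim that $x_j$ is a bounded distance from $[x_0,x_{j+1}]$. Otherwise $[x_j,x_0]$ and $[x_j,x_{j+1}]$ are very long and make a very small angle. The second segment lies on a lift of a component of $\phi\gamma$. By Lemma \ref{crosslem}, it crosses a lift of some $b$ at a definite angle, at distance between $1$ and $R_0+1$ from $x_j$. The corresponding lift of $b'$ then separates $x_j$ from both $x_0$ and $x_{j+1}$, so the path crosses it twice. This proves the claim, and it follows that
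\[
d(x_0,x_{j+1})=d(x_0,x_j)+d(x_j,x_{j+1})+O(1).
\]
Sum over many periods. If the closed path has $k$ edges, its translation length is $\sum_{j<k}d(x_j,x_{j+1})+O(k)$.

The same formula holds for the components of $\phi\gamma$. The two families of paths use the same edges, $O(\sum a_k)$ in all when counted with multiplicity. Each discarded component is simple and trivial or peripheral, so it has bounded length. The result follows.
\end{proof}

\section{Train tracks transverse to a multicurve}\label{tracks}

Let $H\subset\Gamma$ be the stabilizer of $\gamma$, and let $\gamma^0=\sum\gamma_k$.

\begin{theorem}\label{chartthm}
There are finitely many charts $V_1,\dots,V_p$ whose $H$-translates cover almost all of $\ML$, and on each of which every $i(\gamma_k,\cdot)$ is linear and $i(\gamma,\cdot)\gg\|\cdot\|$.
\end{theorem}

\begin{proof}
Suppose first that $h=2$. By Lemma \ref{maxlem}, each $i(\gamma_k,\cdot)$ is piecewise linear with rational breaks, so it is linear on the cones of a fine enough Farey subdivision. If $i(\gamma,\cdot)$ is positive off the origin, we are done. Otherwise all the $i(\gamma_k,\cdot)$ are multiples of $i(c,\cdot)$ for one simple curve $c$, and the twist about $c$ lies in $H$. Complete $c$ to a basis $c,e$ of $\integers^2$, and take the charts spanned by $e,\,e+c$ and by $e+c,\,e+2c$.

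Now let $h>2$. Call $\lambda$ \emph{generic} if it is minimal and filling, and every train track carrying it is maximal. Almost every $\lambda$ is generic. Fix such a $\lambda$.

Consider branched one-manifolds $\tau\subset S$ which are transverse to $G$, meet $G$ only at midpoints of edges, and have the points of $\tau\cap G$ as their switches. Bivalent switches are allowed. Suppose that $\tau$ has positive weights $w$ \emph{representing} $\lambda$: replacing branches by bands of leaves gives $\lambda$, up to isotopy and cutting and regluing along leaves. The total weight of the switches on $\gamma_k$ is then at least $i(\gamma_k,\lambda)$. Call $\tau$ \emph{taut} if equality holds for all $k$. In that case no band of leaves in $\widetilde S$ crosses a lift of a $\gamma_k$ twice.

A taut $\tau$ exists. Push the geodesic lamination $\lambda$ slightly off the vertices of $G$. Then $G$ cuts it into finitely many families of parallel compact arcs. Collapse each family to a branch, and slide the endpoints to the midpoints of the edges. We choose a taut $\tau$ with as few branches as possible.

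\emph{The branched manifold $\tau$ is a train track.} No complementary region has a smooth circle of $\tau$ in its boundary, since $\lambda$ has no closed leaves. No region is a monogon, since the leaves along it would cross a lifted edge of $G$ twice.

Suppose that a region is a bigon. Regard its sides $\sigma_1,\sigma_2$ as vectors counting branches. For small $x$, the weights $w+x(\sigma_2-\sigma_1)$ are obtained by pushing a band of width $|x|$ across the bigon, so they also represent $\lambda$. The total weight of the switches on $\gamma_k$ is an affine function of $x$ with a minimum at $0$, and so is constant. If $\sigma_1\ne\sigma_2$, we can keep pushing until some weight vanishes, which contradicts the choice of $\tau$. If $\sigma_1=\sigma_2$, every branch on the boundary of the bigon has the bigon on both sides. The bigon is then the only region and $\chi(S)=0$, which is false. So $\tau$ is a train track. It is recurrent, and it is maximal because $\lambda$ is generic.

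\emph{The track $\tau$ is transversely recurrent.} Let the sides of a complementary trigon have $n_1,n_2,n_3$ branches. The arcs of $\gamma^0$ in the trigon have $n_l-1$ endpoints on the $l$-th side, one at each interior switch. By tautness each arc joins two different sides. So $n_1-1\le(n_2-1)+(n_3-1)$, and the $n_l$ satisfy the strict triangle inequalities. Giving each branch length $1$ therefore defines a positive tangential measure. By strictness, such a measure still exists after combing $\tau$ to a trivalent track. This implies transverse recurrence \cite[\S\S1.3--1.4]{ph}.

So $\tau$ defines a chart, with $\lambda$ in its interior. By \eqref{convexfact}, on this chart $i(\gamma_k,\cdot)$ equals the total weight of the switches on $\gamma_k$. Every branch ends at a switch, so $i(\gamma,\cdot)\gg\|\cdot\|$ there.

Finally, cut $S$ along $G$. The branches of $\tau$ become nontrivial, pairwise non-isotopic arcs with disjoint interiors and with endpoints in a fixed finite set. There are finitely many such arc systems up to homeomorphisms fixing $G$ pointwise, and these homeomorphisms represent elements of $H$.
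\end{proof}

We fix the charts $V_j$ constructed in this proof. Let $\alpha_j$ be the lamination which Theorem \ref{comparethm} attaches to $V_j$.

\begin{lemma}\label{arclem}
Suppose that $\gamma$ is integral.
\begin{enumerate}
\item For any $j,l$, only finitely many $\phi\in\Gamma$ satisfy $\phi\alpha_l=\alpha_j$ and $m(\phi V_l\cap V_j)>0$.
\item If $\lambda$ lies in a fixed bounded subset of $V_j$ and has all weights at least $r$, where $0<r\le1$, then $i(\alpha_j,\mu)+i(\lambda,\mu)\gg r\|\mu\|$ for all $\mu\in\ML$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $h=2$ both claims are elementary, since the direction of $\alpha_j$ is not in $V_j$. Let $h>2$. Draw the resolution $\alpha_j$ along $G$, and draw $\lambda\in V_j$ along the track. The total measure of their crossings is $i(\gamma,\lambda)=i(\alpha_j,\lambda)$. So they are in minimal position, the leaves miss the discarded components, and a leaf crosses $\alpha_j$ at every switch and nowhere else.

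(1) For generic $\lambda$, let $T(\alpha_j,\lambda)$ be the set of triples $(c_-,c,c_+)$ of lifts of geodesic components of $\alpha_j$ which are crossed in succession by some leaf, modulo deck transformations. If $\lambda\in V_j$, each triple is read off from a train path of bounded length. So $T(\alpha_j,\lambda)$ belongs to a finite list of finite sets. Each $\phi$ in (1) sends a set on the list for $V_l$ to a set on the list for $V_j$. It is therefore enough to show that the group preserving both $\alpha_j$ and $T=T(\alpha_j,\lambda)$ is finite.

The pairs $(c_-,c)$ record the arcs of $\lambda$ in $S\setminus\alpha_j$, and these arcs fill $S\setminus\alpha_j$. So a finite index subgroup of our group consists of multitwists along $\alpha_j$. Twisting $k$ times about the curve under $c$ moves $c_+$ by $k$ periods along $c$ relative to $c_-$, and different $k$ give inequivalent triples. Hence no nontrivial multitwist preserves the finite set $T$.

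(2) Suppose first that $i(\alpha_j,\mu)=0$. The arcs into which $\alpha_j$ cuts the leaves form an arc system independent of $\lambda$, with weights that are sums of branch weights. So $i(\lambda,\mu)$ is a linear combination of the branch weights of $\lambda$ with nonnegative coefficients. Comparing with a fixed generic $\lambda_0\in V_j$, we get
\[
i(\lambda,\mu)\gg r\,i(\lambda_0,\mu)\gg r\|\mu\|.
\]
The last step is by compactness, since no nonzero $\mu$ misses both $\alpha_j$ and $\lambda_0$.

Now let $\mu$ be arbitrary, with $\|\mu\|=1$. Cover $\ML$ by finitely many simplicial cones on which $i(\alpha_j,\cdot)$ is linear. Write $\mu$ in terms of the generators of its cone, and drop the generators which cross $\alpha_j$. We obtain $\mu'$ with $i(\alpha_j,\mu')=0$ and $|\mu-\mu'|\ll i(\alpha_j,\mu)$. The first case and \eqref{lip} give $i(\lambda,\mu)\ge cr-O(i(\alpha_j,\mu))$ with $c>0$.
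\end{proof}

\begin{corollary}\label{partition}
For any multicurve $\gamma$ there are functions $\chi_j:\ML\to[0,1]$, supported on $V_j$, with $\sum_j\sum_{\phi\in H}\chi_j(\phi\lambda)=1$ for almost every $\lambda$. Each $\chi_j$ is a finite rational combination of indicator functions of rational polyhedral cones.
\end{corollary}

\begin{proof}
Let $\alpha_j^0$ be the resolution of $\gamma^0$ attached to $V_j$. If $\phi\in H$ and $m(\phi V_l\cap V_j)>0$, then
$i(\phi\alpha_l^0,\cdot)=i(\gamma^0,\cdot)=i(\alpha_j^0,\cdot)$
on an open cone. A high power of a suitable pseudo-Anosov map moves all of $\cB$ into this cone, so $\phi\alpha_l^0=\alpha_j^0$. By Lemma \ref{arclem}(1), applied to $\gamma^0$, there are finitely many such pairs $(\phi,l)$. Put $\chi_j=1/\sum\one_{\phi V_l}$ on $V_j$, the sum being over these pairs. Almost everywhere on $V_j$ the denominator equals the $H$-invariant function $\sum_l\sum_{\phi\in H}\one_{\phi V_l}$, and the claim follows.
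\end{proof}

\section{Quadratic differentials and matrix coefficients}\label{spectral}

Let $\cQ\subset\ML\times\ML$ be the open set of pairs $(\xi,\eta)$ such that $i(\xi,\mu)+i(\eta,\mu)>0$ for all $\mu\ne0$. These are exactly the pairs of foliations $(|dx|,|dy|)$ of nonzero marked quadratic differentials with at most simple poles at the punctures \cite{gm}. The area of the differential is $i(\xi,\eta)$. The group $\Gamma$ acts properly discontinuously on $\cQ$, commuting with $\SL(2,\reals)$. The measure $m\times m$ is the Masur--Veech measure up to a constant. On the area one locus of $\Gamma\backslash\cQ$ it induces a finite, ergodic, $\SL(2,\reals)$-invariant measure \cite{masur}.

For a function $F$ on $\cQ$, put $\overline F=\sum_{\phi\in\Gamma}F\circ\phi$. We normalize the measure on $\Gamma\backslash\cQ$ so that $\int\overline F=\int F$, and let $\mathfrak v$ be the measure of the set of differentials of area at most $1$. Put
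\[
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
u^+_x=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
u^-_x=\begin{pmatrix}1&0\\x&1\end{pmatrix}.
\]
Then $g_t(\xi,\eta)=(e^t\xi,e^{-t}\eta)$. Also $u_x^+(\xi,\eta)=(\xi',\eta)$ and $u_x^-(\xi,\eta)=(\xi,\eta')$, where
\begin{equation}\label{horo}
|\xi'-\xi|\le|x|\,\|\eta\|,\qquad|\eta'-\eta|\le|x|\,\|\xi\|.
\end{equation}
Indeed, $i(\xi,b)$ and $i(\eta,b)$ are the horizontal and vertical variations of a flat geodesic representative of $b$ (which may pass through punctures), and linear maps preserve flat geodesics.

We need the following result of Avila and Gou\"ezel \cite[Main Theorem]{ag}.

\begin{theorem}\label{agthm}
For every $\delta>0$, the spectrum in $[0,1/4-\delta]$ of the foliated hyperbolic Laplacian of the Masur--Veech measure on the area one locus of $\Gamma\backslash\cQ$ consists of finitely many eigenvalues.
\end{theorem}

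Define $0=s_0<s_1<\cdots$ as in the introduction. Let $\SL(2,\reals)$ act on $L^2(\Gamma\backslash\cQ)$ by $gv=v\circ g^{-1}$. This representation is a multiple of the one on the area one locus. Its invariant vectors are the functions of area. Fix $0<\theta<\beta\le1$, with $\theta$ not among the $s_j$. Let $\cP$ be the finite dimensional space spanned by the functions $e^{-s_jt}$ with $s_j<\theta$. Put
\[
\|v\|_\pm=\|v\|_2+\sup_{0<x\le1}x^{-\beta/2}\|u_x^\pm v-v\|_2 .
\]
The next estimate asks for so little regularity that we will be able to apply it to discontinuous functions.

\begin{theorem}\label{coeffthm}
If $\|v\|_+$ and $\|v'\|_-$ are finite, there is $P\in\cP$ such that
\[
\langle g_tv,v'\rangle=P(t)+O\bigl(e^{-\theta t}\|v\|_+\|v'\|_-\bigr)\qquad(t\ge0).
\]
The constant term of $P$ is the inner product of $v'$ with the invariant part of $v$.
\end{theorem}

\begin{proof}
Let $D,U^+,U^-$ be the generators of $g_t,u^+_x,u^-_x$. In a nontrivial irreducible unitary representation, the Casimir operator $D^2+2D+4U^-U^+$ is a scalar $\nu^2-1$. Here $\nu\in\sqrt{-1}\,\reals$, or $\nu$ is a positive integer (discrete series), or $0<\nu<1$ (complementary series). The complementary series occurring for us have $\nu=1-s_j$.

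Let $v,v'$ be smooth vectors in such a representation, with $v,v',U^+v,U^-v'$ of norm at most $1$. Put $z(t)=e^t\langle g_tv,v'\rangle$. Since $g_tU^-=e^{-2t}U^-g_t$,
\[
z''-\nu^2z=\rho,\qquad\text{where }\rho(t)=4e^{-t}\langle g_tU^+v,U^-v'\rangle=O(e^{-t}).
\]
Also $z=O(1)$ on $[0,1]$. By Theorem \ref{agthm} there is $0\le\nu_0<1-\theta$ with $1-s_j\le\nu_0$ for all $s_j>\theta$.

Suppose that $\nu$ is imaginary or $0\le\nu\le\nu_0$. The particular solution
$\int_0^t\nu^{-1}\sinh(\nu(t-u))\rho(u)\,du$
is $O((1+t)e^{\nu_0t})$. So is any homogeneous solution which is $O(1)$ on $[0,1]$. This is uniform in $\nu$, by compactness for $|\nu|\le2\pi$ and by periodicity for $|\nu|>2\pi$.

In the remaining cases use the bounded particular solution $-(2\nu)^{-1}\int_0^\infty e^{-\nu|t-u|}\rho(u)\,du$, so that $z=ce^{\nu t}+c'e^{-\nu t}+O(1)$. For the finitely many $\nu=1-s_j$ with $0<s_j<\theta$, the values at $t=0,1$ give $c,c'=O(1)$. For the discrete series, $c=0$ because matrix coefficients tend to zero, and then $c'=O(1)$.

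Smooth vectors are a core for $U^\pm$, so these estimates extend to the domains of those operators. Integrate over the decomposition into irreducibles, using the Cauchy--Schwarz inequality. In $L^2(\Gamma\backslash\cQ)$ we get
\[
\langle g_tv,v'\rangle=\sum_{s_j<\theta}c_je^{-s_jt}+O(Xe^{-\theta t}),\qquad c_j=O(X),
\]
where $X=(\|v\|_2+\|U^+v\|_2)(\|v'\|_2+\|U^-v'\|_2)$, and $c_0$ comes from the invariant vectors. This holds trivially for $t<0$ as well.

Now decompose $v=\sum_{k\ge0}v_k$ by the spectral theorem for $U^+$. The piece $v_0$ has frequencies $|\omega|\le1$, and $v_k$ has frequencies $2^{k-1}<|\omega|\le2^k$. Taking $x=2^{-k}$ shows that $\|v_k\|_2\ll2^{-k\beta/2}\|v\|_+$. Decompose $v'=\sum v_l'$ likewise, using $U^-$. If $e^{2a}=2^k$ and $e^{2a'}=2^l$, then
\[
\|U^+g_av_k\|_2\le\|v_k\|_2,\qquad \|U^-g_{-a'}v_l'\|_2\le\|v_l'\|_2 .
\]
Apply the previous estimate to $\langle g_tv_k,v_l'\rangle=\langle g_{t-a-a'}g_av_k,g_{-a'}v_l'\rangle$. The coefficients of the $e^{-s_jt}$, and the constant multiplying the error $e^{-\theta t}$, are all
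\[
O\bigl(2^{(k+l)(\theta-\beta)/2}\|v\|_+\|v'\|_-\bigr).
\]
Since $\theta<\beta$, we can sum over $k$ and $l$.
\end{proof}

\section{Counting}\label{counting}

Let $\ell$ be a length function which is $\beta$-H\"older on bounded subsets of $\ML$, where $0<\beta\le1$. Put
\[
M=\begin{cases}0&\text{if the weights of $\gamma$ are rational},\\ h(h+1)&\text{otherwise.}\end{cases}
\]
In the first case we rescale so that $\gamma$ is integral. We write $L=e^t$ and study
\[
\Delta(t)=L^{-h}\bigl(N(2L)-N(L)\bigr).
\]

\subsection{The count as an integral}
Every $\mu\neq0$ is the first coordinate of a point of the open set $\cQ$. Using a finite Lipschitz partition of unity on $\{\|\mu\|=1\}$, we can therefore choose $K(\mu,\eta)\ge0$ such that:
\begin{itemize}
\item $K$ is invariant under scaling $\mu$, and $\int K(\mu,\eta)\,dm(\eta)=1$ for all $\mu\ne0$;
\item on $\{\|\mu\|=1\}\times\ML$, the function $K$ is Lipschitz and has compact support in $\cQ$.
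\end{itemize}
For each $\gamma'\in\Gamma\gamma$ choose a lamination $\widehat{\gamma'}\preceq\gamma'$ of maximal norm. By Lemma \ref{maxlem}, $\|\widehat{\gamma'}\|\asymp\|\gamma'\|$, and $i(\gamma',\mu)\ll\|\gamma'\|\|\mu\|$ for $\mu\in\ML$. If $\phi^{-1}\cB\subset V_j$, then $\phi\alpha_j\preceq\phi\gamma$ has the same intersection numbers with $\cB$ as $\phi\gamma$, and so $\widehat{\phi\gamma}=\phi\alpha_j$. Define
\[
\Phi_L(\lambda)=\sum_{\phi\in\Gamma}\one_{(1,2]}\bigl(\ell(\phi\gamma)/L\bigr)\,K\bigl(\widehat{\phi\gamma},L\phi\lambda\bigr).
\]

\begin{lemma}\label{unfoldlem}
We have $\Delta(t)=\sum_j\int\chi_j\Phi_L\,dm$. The functions $\Phi_L$ are uniformly bounded. There is $R$, independent of $L$, such that $\Phi_L(\lambda)=0$ whenever $\lambda\in V_j$ and $\|\lambda\|>R$.
\end{lemma}

\begin{proof}
Group the terms by cosets $\phi H$. By Corollary \ref{partition}, a coset with $L<\ell(\phi\gamma)\le2L$ contributes $\int K(\widehat{\phi\gamma},L\phi\lambda)\,dm(\lambda)=L^{-h}$. This proves the formula.

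Suppose that the term of $\phi$ is nonzero. By Lemma \ref{crosslem}, the pair $(\widehat{\phi\gamma}/L,L\phi\lambda)$ lies in a fixed compact subset of $\cQ$. Hence
\[
f_\phi(\mu):=i(\phi\gamma,\mu)/L+L\,i(\phi\lambda,\mu)\asymp\|\mu\|\qquad(\mu\in\ML).
\]
If the term of $\psi$ is also nonzero, then $\|\phi\psi^{-1}b\|\ll f_\phi(\phi\psi^{-1}b)=f_\psi(b)\ll1$ for $b\in\cB$. So there are boundedly many nonzero terms. Finally $i(\gamma,\lambda)=i(\phi\gamma/L,L\phi\lambda)\ll1$, which bounds $\|\lambda\|$ on $V_j$.
\end{proof}

In particular $N(L)\ll L^h$. For the filling multicurve $\sum_{b\in\cB}b$ this gives the known bound
\begin{equation}\label{ball}
\#\{\phi\in\Gamma\mid\|\phi\|\le L\}\ll L^h.
\end{equation}

\subsection{Thickening}
Fix a large $R$ as in Lemma \ref{unfoldlem}. Let $\epsilon>0$ be small, and let $r=A\epsilon$, where $A$ is a large constant chosen in the next proof. Put
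\begin{align*}
B_j&=\{\xi\in\ML\mid|\xi-\alpha_j|\le\epsilon\},\\
W_j&=\{\lambda\in V_j\mid\|\lambda\|\le R,\text{ and all weights of $\lambda$ are at least }r\}.
\end{align*}
Then $m(B_j)\gg\epsilon^h$. By \eqref{lip} and Theorem \ref{chartthm}, $i(\xi,\cdot)\gg\|\cdot\|$ on $V_j$ for all $\xi\in B_j$.

\begin{lemma}\label{multlem}
We have $B_j\times W_j\subset\cQ$. For each $q\in\cQ$, the number of $\phi\in\Gamma$ with $\phi q\in B_j\times W_j$ is $O(\epsilon^{-M})$.
\end{lemma}

\begin{proof}
We may assume that $q=(\xi,\lambda)\in B_j\times W_j$. Put $f=i(\xi,\cdot)+i(\lambda,\cdot)$, which is $O(1)$-Lipschitz. We bound $f$ from below, which also proves the first claim. Note that if $\phi q\in B_j\times W_j$, then
\begin{equation}\label{sumf}
\sum_{b\in\cB}f(\phi^{-1}b)=\|\phi\xi\|+\|\phi\lambda\|\ll1.
\end{equation}

Let $\gamma$ be integral. For large $A$, Lemma \ref{arclem}(2) and \eqref{lip} give $f\gg r\|\cdot\|$. So $\|\phi\|\ll1/r$ by \eqref{sumf}, and
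\[
|\phi\alpha_j-\alpha_j|\le|\phi\alpha_j-\phi\xi|+|\phi\xi-\alpha_j|\ll1/A+\epsilon,
\]
with a constant independent of $A$. The left side is an integer. So it vanishes if $A$ is large and $\epsilon$ is small, and Lemma \ref{arclem}(1) applies.

Now let $\gamma$ be arbitrary. By Lemma \ref{mmlem}, a simple curve $c$ either has $i(\lambda,c)\ge r$, or lies in $V_j$ and so has $i(\xi,c)\gg1$. Thus $f\ge r$ on all nonzero integral laminations. Let $\|\mu\|=1$. Write $\mu$ in one of finitely many simplicial cones with integral generators, and apply Dirichlet's approximation theorem to its $h$ coordinates. For each large integer $k$ we get an integer $1\le Q\le k^h$ and a nonzero integral lamination within $O(1/k)$ of $Q\mu$. Taking $k$ about a large constant times $1/r$, we find $Qf(\mu)\ge r/2$. So $f\gg r^{h+1}\|\cdot\|$. By \eqref{sumf}, $\|\phi\|\ll r^{-h-1}$, and \eqref{ball} finishes the proof.
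\end{proof}

Let $\delta$ be a large constant times $\epsilon^\beta$. Fix a nonnegative Lipschitz function $K_1$ with compact support in $\cQ$, equal to $1$ on a neighborhood of $\supp K\cap\{1/2\le\ell(\mu)\le3\}$. Define three functions on $\cQ$:
\begin{align*}
\Psi(\xi,\lambda)&=\sum_j m(B_j)^{-1}\one_{B_j}(\xi)\,\one_{W_j}(\lambda)\,\chi_j(\lambda),\\
F(\mu,\eta)&=\one_{(1,2]}(\ell(\mu))\,K(\mu,\eta),\\
E(\mu,\eta)&=\bigl(\delta+\one_{[1-\delta,1+\delta]\cup[2-\delta,2+\delta]}(\ell(\mu))\bigr)K_1(\mu,\eta).
\end{align*}
Note that $\int\Psi\ll1$. Put
\[
I_F(t)=\langle g_t\overline F,\overline\Psi\rangle=\int_{\cQ}\overline F(\xi/L,L\lambda)\,\Psi(\xi,\lambda)\,dm(\xi)\,dm(\lambda),
\]
and define $I_E$ in the same way.

\begin{lemma}\label{thicklem}
If $\epsilon$ is small enough and $\epsilon L$ is large enough, then
\[
|\Delta(t)-I_F(t)|\ll\epsilon+I_E(t).
\]
\end{lemma}

\begin{proof}
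Restricting the integrals in Lemma \ref{unfoldlem} to the $W_j$ changes them by $O(\epsilon)$. So let $(\xi,\lambda)\in B_j\times W_j$. It is enough to show that the term of $\phi$ in $\Phi_L(\lambda)$ differs from $F(\phi\xi/L,L\phi\lambda)$ by $O(E(\phi\xi/L,L\phi\lambda))$. We may assume that one of these two terms is nonzero.

Then $\|\phi\lambda\|\ll1/L$, so $i(\phi^{-1}b,\lambda)<r$ for all $b\in\cB$. By Lemma \ref{mmlem}, $\phi^{-1}\cB\subset V_j$. Hence $\widehat{\phi\gamma}=\phi\alpha_j$, Theorem \ref{comparethm} applies, and
\[
\|\phi\|=\sum_b\|\phi^{-1}b\|\ll\sum_b i(\alpha_j,\phi^{-1}b)=\|\phi\alpha_j\|.
\]
By \eqref{lip}, $|\phi\xi-\phi\alpha_j|\ll\epsilon\|\phi\alpha_j\|$. So $\|\phi\xi\|\asymp\|\phi\alpha_j\|\asymp L$, whichever term was nonzero. It follows that
\[
|\phi\xi/L-\widehat{\phi\gamma}/L|\ll\epsilon,\qquad|\ell(\phi\xi/L)-\ell(\phi\gamma)/L|\ll\epsilon^\beta+1/L\ll\epsilon^\beta.
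\]
Thus $K_1(\phi\xi/L,L\phi\lambda)=1$, and the two values of $K$ differ by $O(\epsilon)$. The two indicator functions agree unless $\ell(\phi\xi/L)$ is within $\delta$ of $1$ or $2$.
\end{proof}

\begin{lemma}\label{normlem}
We have $\|\overline F\|_+\ll1$, $\|\overline E\|_+\ll1$ and $\|\overline\Psi\|_-\ll\epsilon^{-(h+M)/2}$.
\end{lemma}

\begin{proof}
For $J\ge0$ on $\cQ$ and $u\in\SL(2,\reals)$,
\[
\|\overline J\|_2^2\le\|\overline J\|_\infty\|J\|_1,\qquad
\|u\overline J-\overline J\|_2^2\le\|\overline J\|_\infty\|uJ-J\|_1.
\]
The functions $\overline F$ and $\overline E$ are bounded, by proper discontinuity. By \eqref{horo}, on bounded sets $u_x^+$ moves $\mu$ by $O(x)$, and so changes $\ell(\mu)$ by $O(x^\beta)$. The functions $F$ and $E$ are Lipschitz apart from jumps on at most four level sets of $\ell$, and $m\{\ell\le y\}$ is a constant times $y^h$. So $\|u_x^+J-J\|_1\ll x^\beta$ for $J=F,E$.

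By Lemma \ref{multlem}, $\|\overline\Psi\|_\infty\ll\epsilon^{-h-M}$. On bounded sets, $u^-_x$ fixes $\xi$ and moves $\lambda$ along a path of diameter $O(x)$. The function $\one_{W_j}\chi_j$ is locally constant off a bounded number of polyhedra of dimension $h-1$ and bounded diameter. The $O(x)$-neighborhood of these has measure $O(x)$. So $\|u_x^-\Psi-\Psi\|_1\ll x\le x^\beta$.
\end{proof}

\subsection{The asymptotic expansion}
Let
\[
\mathfrak c(\gamma)=\sum_j\int_{\{i(\gamma,\cdot)\le1\}}\chi_j\,dm .
\]
This is the Thurston volume of $\{i(\gamma,\cdot)\le1\}$ modulo $H$. It is finite and positive by Theorem \ref{chartthm}.

\begin{theorem}\label{mainthm}
Let $\gamma$ be any multicurve on $S$, and let $\ell$ be a length function which is $\beta$-H\"older on bounded subsets of $\ML$. Let $M=0$ if $\gamma$ has rational weights, and $M=h(h+1)$ otherwise. There are constants $C_j$ such that, for every
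\[
0<\kappa<\frac{2\beta^2}{h+M+2\beta}
\]
and all $L\ge1$,
\[
N(L)=\sum_{s_j<\kappa}C_jL^{h-s_j}+O(L^{h-\kappa}).
\]
The leading coefficient is $C_0=m\{\ell\le1\}\,\mathfrak c(\gamma)/\mathfrak v>0$.
\end{theorem}

\begin{proof}
Define $\theta<\beta$ by $\kappa=2\beta\theta/(h+M+2\beta)$; then $\kappa<\theta$. Increasing $\kappa$ slightly, we may assume that neither $\kappa$ nor $\theta$ is among the $s_j$. For a large integer $T$, take $\epsilon=e^{-\kappa T/\beta}$. Then $\epsilon e^T\to\infty$, and
\[
\epsilon^\beta=\epsilon^{-(h+M)/2}e^{-\theta T}=e^{-\kappa T}.
\]
By Theorem \ref{coeffthm} and Lemma \ref{normlem}, there are $P_T,P_T'\in\cP$ such that on $[T,T+2]$
\[
I_F=P_T+O(e^{-\kappa T}),\qquad I_E=P_T'+O(e^{-\kappa T}).
\]

We first bound $I_E$. For a fixed $q=(\xi,\lambda)$, only $O(1)$ elements $\phi$ have $g_{-t}\phi q\in\supp K_1$ for some $t\in[T,T+2]$. For each of them, $e^{-t}\ell(\phi\xi)$ is within $\delta$ of $1$ or $2$ on a set of $t$ of measure $O(\delta)$. Hence $\int_T^{T+2}I_E\,dt\ll\delta$. Since $I_E\ge0$, we get $\int_T^{T+2}|P_T'|\,dt\ll e^{-\kappa T}$. The space $\cP$ is finite dimensional and translation invariant, so $P_T'$, and with it $I_E$, is $O(e^{-\kappa T})$ on $[T,T+2]$. Lemma \ref{thicklem} now gives
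\[
\Delta=P_T+O(e^{-\kappa T})\qquad\text{on }[T,T+2].
\]

Next we remove the dependence on $T$. Write $P_T(t)=\sum c_{j,T}e^{-s_jt}$. On $[T+1,T+2]$ we have $P_{T+1}-P_T=O(e^{-\kappa T})$, and so
\[
c_{j,T+1}-c_{j,T}=O(e^{(s_j-\kappa)T}).
\]
If $s_j>\kappa$, this gives $c_{j,T}=O(e^{(s_j-\kappa)T})$. If $s_j<\kappa$, then $c_{j,T}$ has a limit $c_j$, and $c_{j,T}-c_j=O(e^{(s_j-\kappa)T})$. Therefore
\[
\Delta(t)=\sum_{s_j<\kappa}c_je^{-s_jt}+O(e^{-\kappa t}).
\]
As $\Delta$ is bounded, this holds for all real $t$. Substituting it in
\[
N(L)=\sum_{k\ge1}(2^{-k}L)^h\,\Delta\bigl(\log(2^{-k}L)\bigr)
\]
gives the expansion, with $C_j=c_j/(2^{h-s_j}-1)$. The coefficients of such an expansion are unique, so they do not depend on $\kappa$.

It remains to find $c_0$. The invariant part of $\overline F$ is a bounded, compactly supported function $f$ of the area, and
\[
\mathfrak v\int_0^\infty f(y)\,hy^{h-1}\,dy=\int F=(2^h-1)\,m\{\ell\le1\}.
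\]
By Theorem \ref{coeffthm}, $c_{0,T}=\int f(i(\xi,\lambda))\Psi(\xi,\lambda)$. Since $R$ is large, replacing $W_j$ by $V_j$ in this integral changes it by $O(\epsilon)$. Since $\chi_j$ is invariant under scaling,
\[
\int f(i(\xi,\lambda))\chi_j(\lambda)\,dm(\lambda)=\int_{\{i(\xi,\cdot)\le1\}}\chi_j\,dm\cdot\int_0^\infty f(y)\,hy^{h-1}\,dy .
\]
For $\xi\in B_j$ we have $i(\xi,\cdot)=(1+O(\epsilon))\,i(\gamma,\cdot)$ on $V_j$. Letting $T\to\infty$ gives $c_0=(2^h-1)\,m\{\ell\le1\}\,\mathfrak c(\gamma)/\mathfrak v$.
\end{proof}

\begin{corollary}\label{powercor}
There is $\kappa>0$, depending only on $g$ and $n$, such that $N(L)=C_0L^h+O(L^{h-\kappa})$ for every multicurve and every length function.
\end{corollary}

\begin{proof}
By Theorem \ref{holderthm} we can always take $\beta=1/3$. Let $\kappa$ be the smaller of $1/(5(h+1)^2)$ and, if it exists, $s_1$.
\end{proof}

\begin{corollary}\label{kcor}
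Let $X$ be a complete hyperbolic metric on the interior of $S$, and let $k\ge0$. There are constants $C_j$ such that, for every $0<\kappa<1/(3g-2+n)$, the number of primitive closed geodesics on $X$ with exactly $k$ self-intersections and length at most $L$ is
\[
\sum_{s_j<\kappa}C_jL^{h-s_j}+O(L^{h-\kappa}).
\]
\end{corollary}

\begin{proof}
Apart from finitely many peripheral ones, these geodesics form finitely many orbits of curves. Apply Theorem \ref{mainthm} to each orbit, with $\beta=1$ and $M=0$.
\end{proof}

The case $k=1$ refines the count in \cite{rivin}.

The charts also give information about the leading coefficient. Mirzakhani \cite{mir16} asserted that it is rational up to normalization. As noted in \cite{lrst}, her proof covers at least the filling case, while the method of \cite{lrst} leads in general to an infinite union of simplices.

\begin{corollary}
If $\gamma$ has rational weights, then $\mathfrak c(\gamma)$ is rational.
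\end{corollary}

\begin{proof}
By Theorem \ref{chartthm} and Corollary \ref{partition}, it is a finite rational combination of volumes of rational polytopes.
\end{proof}

Theorem \ref{mainthm} cannot hold in general with $\kappa>1$. Indeed, if $\ell$ is intersection with a filling curve and $\gamma$ is integral, then $N$ is constant between consecutive integers. We have not been able to close the gap between $2/(h+2)$ and $1$.

\begin{question}
Is $N(L)=C_0L^h+O(L^{h-1+\varepsilon})$ for every $\varepsilon>0$, every curve and every hyperbolic metric?
\end{question}

\end{document}
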